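\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Red}{\operatorname{Red}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\run}{\operatorname{run}}
\newcommand{\wid}{\operatorname{wid}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Z}{\mathbb Z}

\title[Reduced words and growth in braid groups]{Automata, reduced words and transcendental growth in braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Braid groups, growth series, reduced words, automata, Garside normal form}
\subjclass[2020]{Primary 20F36; secondary 20F10; 20F65; 05A15; 68Q45}

\begin{document}

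\begin{abstract}
In this article, we prove that for every sufficiently large $n$ the growth series of the braid group $B_n$ with respect to the Artin generators is transcendental, and that its language of reduced words is not regular. In particular, $B_n$ has no geodesic automatic structure on these generators, in contrast with Coxeter groups. The proof has two parts: (1) a factorization of Garside normal forms along which the word length modulo the half twist is exactly additive; (2) a family of braids that absorb arbitrarily many full twists at a positive but bounded cost.
\end{abstract}

\maketitle

\section{Introduction}

In this article, we study the reduced words of the braid group $B_n$ over the Artin generators $\sigma_1^{\pm1},\dots,\sigma_{n-1}^{\pm1}$, and we show that finite automata cannot describe them when $n$ is large. Background on braids and automata may be found in~\cite{EM,Ep}, and background on generating functions in~\cite{FS}.

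\smallskip

The \emph{length} $\ell(g)$ of a braid $g$ is the least number of letters in a word representing~$g$. A word is \emph{reduced} if it achieves this minimum, and $\Red(B_n)$ is the language of reduced words. The \emph{growth series} of $B_n$ is
\[
F_n(z)=\sum_{g\in B_n}z^{\ell(g)}.
\]
Our main result gives a negative answer to the question of whether these series are always rational.

\begin{thm}\label{thm:Main}
For every sufficiently large $n$, the series $F_n(z)$ is transcendental. More precisely, its radius of convergence $\rho$ lies in $(0,1)$, and there is $A\geq0$ such that, as $t\to0^+$,
\[
F_n(\rho-t)=\frac{A}{t^2}+\frac{\Omega(t)}{t},\qquad\text{with }\Omega(t)\to+\infty\text{ and }\Omega(t)=O\big(\log(1/t)\big).
\]
\end{thm}

The same tools settle the corresponding question for the language of all reduced words.

\begin{thm}\label{thm:Red}
For every sufficiently large $n$, the language $\Red(B_n)$ is not regular. Equivalently, $B_n$ has infinitely many cone types.
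\end{thm}

\begin{cor}\label{cor:Main}
For every sufficiently large $n$, no regular or unambiguous context-free sublanguage of $\Red(B_n)$ contains exactly one word for each braid. Moreover, no automatic structure on $B_n$ consists of reduced words. In particular, $B_n$ is not shortlex automatic on the Artin generators.
\end{cor}

These three statements are proved in \S\ref{se:Count}. We have not made the lower bound on $n$ explicit, and our method does not decide the case $n=4$.

\smallskip

The motivation comes from Coxeter groups. In 1993, B.~Brink and R.~Howlett \cite{BH} proved that these groups are shortlex automatic, and their small roots also show that the language of reduced words is regular. C.~Hohlweg, P.~Nadeau and N.~Williams~\cite{HNW} obtained automata for this language from Garside shadows, which originate in the Garside theory of Artin--Tits monoids~\cite{DDH}. Their two conjectures on minimal automata were proved by J.~Parkinson and Y.~Yau~\cite{PaY} and by P.~Przytycki and Y.~Yau~\cite{PrY}. It is natural to ask whether this theory extends from Coxeter groups to Artin--Tits groups.

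Several results pointed towards a positive answer. R.~Charney~\cite{Ch} proved that Artin--Tits groups of spherical type have rational growth when all simple elements are taken as generators. For the standard generators, rationality and regularity were established for $B_3$ by L.~Sabalka~\cite{Sa}, in dihedral type by J.~Mairesse and F.~Math\'eus~\cite{MM}, and in large type by D.~Holt and S.~Rees~\cite{HR}. To our knowledge, both questions were open for every $B_n$ with $n\geq4$; see J.~Fromentin's experiments~\cite{Fr}. M.~Paterson and A.~Razborov~\cite{PR} showed that recognizing reduced braid words is co-NP-complete when $n$ is part of the input, but this gives no information on a fixed group. Transcendental growth series were known to occur in other groups, such as the higher Heisenberg groups~\cite{St}.

\smallskip

Let us explain where the term $\Omega(t)/t$ comes from. We sort the braids into cosets $g\langle\Delta\rangle$, where $\Delta$ is the half twist, and we consider the set of exponents $j$ that minimize $\ell(g\Delta^j)$. In \S\ref{se:Normal} and \S\ref{se:Cuts}, we factor the normal form of $g$ into independent blocks, in such a way that this set is the sum of the sets attached to the blocks. Its size accounts for the term $A/t^2$. In \S\ref{se:Phases}, we construct braids with a single optimal exponent, for which a bounded number of extra letters gives access to arbitrarily many other exponents. A long normal form typically contains the larger members of this family only rarely, and they produce a correction that is unbounded but at most logarithmic.

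Several ideas are borrowed. The barriers of \S\ref{se:Normal} are a variant of the blocking braids of S.~Caruso and B.~Wiest~\cite{CaW}, and our index is modelled on a projection of M.~Calvez and B.~Wiest~\cite{CW}. The factorization follows H.~Kesten's treatment of self-avoiding walks by patterns and irreducible bridges~\cite{Ke}. For counting by insertion in word metrics where only weak contraction is available, see I.~Choi~\cite{Choi}. Cables that act as weights, with a single strand woven through them, appear in~\cite{PR}.

\section{Normal paths and barriers}\label{se:Normal}

Fix $n\geq6$ and put $N=\binom n2=\ell(\Delta)$. Except in \S\ref{se:Phases}, the letter $C$ stands for positive constants that depend only on $n$. Conjugation by $\Delta$ is the involution $\tau:\sigma_i\mapsto\sigma_{n-i}$, which preserves $\ell$.

\subsection{Length modulo the half twist}
For $g\in B_n$ and an integer $e\geq0$, we set
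\[
|g|=\min_{j\in\Z}\ell(g\Delta^j),\qquad J_e(g)=\{j\in\Z\mid \ell(g\Delta^j)\leq|g|+e\}.
\]
The set $X=B_n/\langle\Delta\rangle$ of left cosets carries the $B_n$-invariant metric $d(x,y)=|x^{-1}y|$. A word, read from a given braid, traces a path in $X$. The word and the path are \emph{$e$-tight} if the number of letters exceeds the distance between the endpoints by at most $e$, and \emph{tight} if they are $0$-tight. By considering exponent sums, we see that
\begin{equation}\label{eq:Diam}
\diam J_e(g)\leq|g|+e.
\end{equation}
By concatenating words, and applying $\tau$ to the second one if necessary, we get
\begin{equation}\label{eq:Sum}
J_e(g)+J_{e'}(g')\subseteq J_{e+e'}(gg')\qquad\text{whenever }|gg'|=|g|+|g'|.
\end{equation}

\subsection{Normal paths}
We recall some facts from~\cite{EM,Ep}. Write $g\preceq g'$ if $g^{-1}g'$ is positive. The integers $\inf g$ and $\sup g$ are the largest $p$ and the smallest $k$ with $\Delta^p\preceq g\preceq\Delta^k$. A braid $s$ is \emph{simple} if $1\preceq s\preceq\Delta$, that is, if it is positive and any two strands cross at most once. A positive braid $g$ has a greatest simple prefix $\head(g)$, and $\head(gg')=\head(g\head(g'))$ for positive $g,g'$.

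A sequence of simple braids other than $1$ and $\Delta$ is \emph{normal} if $\head(ss')=s$ for any two consecutive factors $s,s'$. This means that every generator which is a prefix of $s'$ is a suffix of $s$. Every braid is uniquely a power of $\Delta$ times the product of a normal sequence. Any two simple braids other than $1$ and $\Delta$ are the first and last factors of some normal sequence~\cite{Be,Ca}.

Given $x,y\in X$ and $g\in x$, there is thus a unique normal sequence $s_1,\dots,s_k$ with $gs_1\cdots s_k\in y$. The cosets of the braids $gs_1\cdots s_i$ are the vertices of the \emph{normal path} $[x,y]$, and the $s_i$ label its edges. Another choice of $g$ gives the same path, with $\tau$ possibly applied to all labels. We have $k\leq d(x,y)\leq Nk$. For a normal path $\gamma$ we write $|\gamma|=|s_1\cdots s_k|$ and $J_e(\gamma)=J_e(s_1\cdots s_k)$.

\begin{defi}
Let $(v,v')$ be an edge of a normal path. A point $x\in X$ is \emph{ahead of} this edge if $[v,x]$ begins with it, and \emph{behind} it if $[x,v']$ ends with it.
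\end{defi}

Normality is a condition on pairs of consecutive edges. So a point that is ahead of an edge is ahead of all earlier edges, and a point that is behind an edge is behind all later edges. Moreover, if $x$ is behind an edge and $y$ is ahead of it, then $[x,y]$ contains this edge. In particular, no point is both ahead of an edge and behind it.

\subsection{Sweeps and barriers}
Consider the braid
\[
h=\sigma_{n-1}\sigma_{n-2}^3\cdots\sigma_2^3\sigma_1^3=(\sigma_{n-1}\sigma_{n-2})(\sigma_{n-2})\cdots(\sigma_3\sigma_2)(\sigma_2)(\sigma_2\sigma_1)(\sigma_1)(\sigma_1),
\]
written on the right as a normal sequence. We call $h$ and $\tau(h)$ \emph{sweeps}, and we put $f=h\tau(h)$. Alternating products of sweeps are normal. The braid $f$ is pure, and all its crossings involve the last strand. The first factor of a sweep occurs nowhere else in the two sweeps, so occurrences of sweeps cannot overlap.

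\begin{defi}
Let $q=4n+4$. A \emph{barrier} of a normal path is a subpath labelled by $q$ alternating sweeps. A \emph{run} is a maximal subpath labelled by at least $q$ alternating sweeps. We denote by $\run(x,y)$ the number of runs of $[x,y]$.
\end{defi}

\begin{lem}\label{lem:Barrier}
Every $x\in X$ is ahead of the first edge of a given barrier or behind its last edge.
\end{lem}

\begin{proof}
After a translation, the barrier goes from $1$ to $G=f^{2n+2}$. Let $g\in x$, and multiply $g^{-1}$ on the right by the successive factors of $G$. Suppose that $\sup$ increases when some factor $s$ is appended. The last factor of the new normal form is then a nontrivial suffix of $s$, so it ends with the last generator of $s$. The remaining factors of $G$ are therefore appended without change. Since the last factor of $G$ is a generator, $x$ is behind the last edge.

Otherwise $\sup(g^{-1}G)=\sup(g^{-1})$. The representative of $x$ with infimum $0$ is then $Gy$, with $y$ positive. We must prove that $\head(Gy)=\sigma_{n-1}\sigma_{n-2}$.

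For a positive braid $p$, let $U(p)$ be the set of pairs of initial positions whose strands do not cross in $\head(p)$. Let $s_i$ be the transposition $(i,i+1)$. We claim that, for $k\geq2$,
\begin{equation}\label{eq:Spread}
\{a,b\}\in U(p),\ \{a,b\}\neq\{i,i+1\}\quad\Longrightarrow\quad\{a,b\},\ s_i\{a,b\}\in U(\sigma_i^kp).
\end{equation}
Indeed, $\head(\sigma_ip)=\sigma_is$, where $s\preceq\head(p)$ and the strands $i,i+1$ do not cross in~$s$. Hence $s_i\{a,b\}\in U(\sigma_ip)$. If the pair is $\{a,i\}$ with $a<i$, or $\{i+1,b\}$ with $b>i+1$, then it also belongs to $U(\sigma_ip)$, because staying to the left of another strand is a transitive relation. The other pairs moved by $s_i$ take one of these two forms after one step. This proves~\eqref{eq:Spread}.

The set $U(y)$ contains a pair other than $\{n-1,n\}$, since otherwise $\Delta\preceq\sigma_{n-1}y$. Multiply $y$ on the left by the successive maximal powers of generators in $\sigma_{n-1}^{-1}G$; all exponents are at least $2$. A pair $\{a,a+1\}$ with $a\leq n-2$ meets $\sigma_{a+1}$ before $\sigma_a$. So after one copy of $f$, the set $U$ contains a pair of non-consecutive integers. Such pairs are never lost, and any two of them are connected, through such pairs, by at most $2n$ transpositions $s_i$. After $2n$ further copies of $f$, they all belong to $U$. From then on, $\{a,a+1\}$ is added by the powers of $\sigma_{a\pm1}$ and can only be removed by a power of $\sigma_a$. The last powers applied are those of $\sigma_1,\dots,\sigma_{n-2}$, in this order. Hence $\head(\sigma_{n-1}^{-1}Gy)=\sigma_{n-2}$, and the result follows.
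\end{proof}

\subsection{The index of a point}
Choose barriers without common edges on a normal path $\gamma$, and let $b_1,\dots,b_K$ be their initial vertices, in order. The \emph{index} $\iota(x)$ of $x\in X$ is the number of these barriers such that $x$ is ahead of their first edge.

\begin{lem}\label{lem:Index}
Let $x,y\in X$.
\begin{enumerate}[(a)]
\item If $\iota(x)+2\leq k\leq\iota(y)$, then $b_k$ lies on $[x,y]$. In particular, it is within distance $Nd(x,y)$ of both $x$ and $y$.
\item We have $|\iota(x)-\iota(y)|\leq d(x,y)+1$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:Barrier}, $x$ is behind the last edge of barrier number $\iota(x)+1$. It is therefore behind the first edge of barrier number $k$, and $y$ is ahead of that edge. This gives (a), and (b) follows by counting edges.
\end{proof}

\begin{lem}\label{lem:Log}
Let $v$ lie on a tight path of length $L$ from $x$ to $y$. Then $[x,y]$ and $[x,v]$ have a common initial subpath containing all but at most $C\log(L+2)$ runs of $[x,v]$. Similarly, $[x,y]$ and $[v,y]$ have a common final subpath containing all but at most $C\log(L+2)$ runs of $[v,y]$. Moreover,
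\[
\run(x,v)+\run(v,y)\leq\run(x,y)+C\log(L+2).
\]
\end{lem}

\begin{proof}
Choose one barrier in each of the $K$ runs of $[x,v]$, so that $\iota(x)=0$ and $\iota(v)=K$. For the first statement, we have to bound $K-\iota(y)$. Write the tight path as $(p_t)$, with $p_0=v$. Divide each side of $0$ into $O(\log(L+2))$ intervals, in such a way that the interval whose endpoint nearest to $0$ is $t$ has length at most $1+|t|/4N$.

Let $\iota(y)<k\leq K$, and discard the $O(\log(L+2))$ values of $k$ of the form $\iota(p_t)+1$ with $t$ a division point. On each side of $0$, Lemma~\ref{lem:Index}(a) applies to $k$ and to the two ends of some interval. So there are $s,t\geq0$ with
\[
d(b_k,p_{-s})\leq N+s/4,\qquad d(b_k,p_t)\leq N+t/4.
\]
Since $d(p_{-s},p_t)=s+t$, we obtain $s+t\leq3N$. Thus $d(b_k,v)\leq5N$, which leaves a bounded number of values of $k$.

The second statement is proved in the same way. The two common subpaths share no edge, since $v$ is ahead of the edges of the first and behind those of the second. The inequality follows.
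\end{proof}

\section{Pivots, cuts and blocks}\label{se:Cuts}

Let $Z(z)=\sum_{x\in X}z^{|x|}$, and let $\rho$ be its radius of convergence. We have $0<\rho<1$, since $B_n/\langle\Delta^2\rangle$ has exponential growth. The sizes of the spheres of $X$ are submultiplicative, so $Z(\rho)=\infty$. We identify $x\in X$ with the normal path $[1,x]$. A set of normal paths, considered up to translation, is \emph{rare} if the sum of $z^{|\gamma|}$ over this set converges for some $z>\rho$.

\subsection{Runs are frequent}

\begin{prop}\label{prop:Runs}
There is an integer $T$ such that the set of $x\in X$ with at most $|x|/T$ runs is rare.
\end{prop}

\begin{proof}
In this proof, constants do not depend on $T$. Let $a_k$ be the number of such $x$ with $|x|=k\geq T$, and put $j=\lfloor k/T\rfloor$. For each of them, fix a tight path from $1$ to $x$. Choose one point in each of its first $j$ consecutive stretches of $T$ points; there are $T^j$ choices. Join $1$, the chosen points and $x$ successively by normal paths. We apply Lemma~\ref{lem:Log} at the middle chosen point, then in each half, and so on. The errors add up to at most $Cj\sum_{i\geq0}2^{-i}\log(2^{i+2}T)$. So our $j+1$ normal paths have at most $Cj\log T$ runs in total.

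Concatenate their normal sequences, inserting at each junction a connecting sequence, taken from a fixed finite list, that contains a whole run and makes the result normal. We obtain $x'\in X$ with $|x'|\leq k+Cj$ and with at most $Cj\log T$ runs. The element $x$ and the chosen points can be recovered from $x'$, the $j$ inserted runs and the connecting sequences. Therefore
\[
a_kT^j\leq(C\log T)^j\,\#\{x'\in X\mid|x'|\leq k+Cj\}.
\]
It follows that $\limsup a_k^{1/k}\leq\rho^{-1}(CT^{-1}\log T)^{1/T}$, which is less than $\rho^{-1}$ for large~$T$.
\end{proof}

\subsection{Pivots}
Fix such a $T$, and put $\varepsilon=1/(8T)$. View a normal path as a segment. Its \emph{height} is a continuous function that increases strictly, by a total of $1$, along each run, and decreases linearly by $\varepsilon$ along each other edge.

\begin{defi}
A run is a \emph{pivot} if the height reached halfway up this run is reached nowhere else on the path.
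\end{defi}

Suppose that this height is reached again later. On the interval between the two points, the total rise equals the total descent. So the number of halfway points in the interval is at most twice its descent. Choosing such intervals greedily from the left, and arguing symmetrically from the right, we see that $x$ has at most $4\varepsilon|x|$ runs that are not pivots. Hence, \emph{outside a rare set, $x$ has at least $|x|/2T$ pivots}.

\begin{lem}\label{lem:Morse}
There is a constant $R$ with the following property. Let $x_0,c,y_0$ be vertices of a normal path $\gamma$, in this order, with $c$ in a pivot. Let $x,y\in X$ satisfy
\[
d(x,x_0)\leq d(c,x_0)/R,\qquad d(y,y_0)\leq d(c,y_0)/R.
\]
Then every $e$-tight path from $x$ to $y$ passes within distance $R(1+e)$ of $c$.
\end{lem}

\begin{proof}
Choose as many barriers without common edges as possible in each run of $\gamma$, and shift their numbering and the index so that $\iota(c)=0$. Since $c$ is in a pivot, the number of edges outside runs between $c$ and a vertex $v$ of $\gamma$ is at most $\varepsilon^{-1}$ times the number of runs met. So $d(c,v)\leq\kappa(|\iota(v)|+1)$ for a constant $\kappa$. Taking $R$ large and doubling $\kappa$, we deduce from Lemma~\ref{lem:Index}(b) that
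\[
\iota(y)\geq d(c,y)/\kappa-2,\qquad-\iota(x)\geq d(c,x)/\kappa-2.
\]

Write the path as $(p_t)$, where $p_0$ is a point nearest to $c$. Assume that $D=d(c,p_0)$ is greater than $e$ and than a large constant. Then
\[
d(c,p_t)\geq\max(D,|t|-e-D)\geq(D+|t|)/4.
\]
Let $\theta=1/(16\kappa)$. The inequality $\iota(p_t)\geq\theta(D+t)$ holds at the final time. Suppose that it holds at a time $t'>0$. Put $u=D+t'$ and $t=\max(0,t'-\lfloor u/8N\rfloor)$. There are two cases.

If $\iota(p_t)\geq\iota(p_{t'})-1$, then $\iota(p_t)\geq\theta u-1$.

Otherwise, consider the integers $k$ with $\iota(p_t)+2\leq k\leq\iota(p_{t'})$. Lemma~\ref{lem:Index}(a) gives $d(c,b_k)\geq u/4-u/8$, so $|k|+2\geq u/8\kappa$. These integers form an interval that avoids $0$ and has a positive upper end. They are thus all positive, and $\iota(p_t)\geq u/8\kappa-4\geq\theta u$.

In both cases, the inequality holds at time $t$ if $t>0$, and $\iota(p_0)>0$ if $t=0$. By descending induction, $\iota(p_0)>0$. The same argument, started from $x$, gives $\iota(p_0)<0$, a contradiction.
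\end{proof}

\subsection{Cuts}
A long pivot forces tight paths through an exact vertex. By \emph{rerouting} a word, we mean replacing it by a word of the same length that represents the same braid. The integer $M\geq q$ in the next definition is chosen in the proof of Lemma~\ref{lem:Cut}.

\begin{defi}
A run is \emph{long} if it has at least $2M$ sweeps. A \emph{cut} is the vertex reached after the first $M$ sweeps of a long pivot.
\end{defi}

\begin{lem}\label{lem:Cut}
There are constants $M$ and $R'$ with the following property. Let $c$ be a cut of $\gamma$, and let $[x_0,y_0]$ be a subpath of $\gamma$ containing the run of $c$. If $d(x,x_0)\leq d(c,x_0)/R'$ and $d(y,y_0)\leq d(c,y_0)/R'$, then every tight word from $x$ to $y$ can be rerouted through~$c$.
\end{lem}

\begin{proof}
Translate so that the run starts at $1$ with the sweep $h$. Let $c_i$ be the vertex reached after $i$ sweeps, so that $c=c_M$. For a braid $g$, let $\chi(g)$ be the signed count of its crossings, with weight $1$ for those involving the strand that starts at position $n$, and weight $-2/(n-2)$ for the others. The weights of all pairs of strands add up to $0$, so $\chi$ is well defined on $X$.

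Call a letter of a path \emph{good} if it is a positive crossing involving this strand. A good letter increases $\chi$ by $1$, and any other letter increases it by at most $1/2$. A word of good letters represents a positive braid of infimum $0$, so it can be rerouted along the normal path between its endpoints. All the letters of the run are good.

We may assume that $R$ is an integer. Let $S$ be large compared with $R$ and $q$, let $M=(8R+1)S$, and then take $R'$ large. We apply Lemma~\ref{lem:Morse} repeatedly, each time to the remaining part of the tight path. This shows that the path passes within distance $R$ of $c_0,c_S,c_{2S},\dots,c_{2M}$, in this order. Between the first and the last of these visits, its length exceeds the increase of $\chi$ by at most $4R$. So at most $8R$ letters there are not good.

Hence, on each side of $c$, some stretch between two consecutive visits has only good letters. We reroute these two stretches along normal paths. By Lemma~\ref{lem:Index}, as $S$ is large, the new word passes through a vertex of the run before $c$, and then through a vertex of the run after $c$. Between these two vertices, its length equals the increase of $\chi$, because it is tight. So all these letters are good, and we can reroute them along the run.
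\end{proof}

The cuts divide a normal path $\gamma$ into \emph{pieces}. We put $\wid(\gamma)=\diam J_0(\gamma)$, and we let $\mu(\gamma)$ be $1$ plus the largest value of $|\cdot|$ on a piece of $\gamma$.

\begin{prop}\label{prop:Add}
Let $\gamma$ be a normal path with pieces $\gamma_0,\dots,\gamma_k$.
\begin{enumerate}[(a)]
\item We have $|\gamma|=\sum|\gamma_i|$ and $J_0(\gamma)=\sum J_0(\gamma_i)$. The same holds for any union of consecutive pieces.
\item There is $D_e\leq C(1+e)^2$ with the following property. Given a union of consecutive pieces and $D_e$ consecutive cuts in it, every $e$-tight word between its endpoints can be rerouted through one of these cuts.
\item Every element of $J_e(\gamma)$ is within $C(1+e)^3\mu(\gamma)$ of an element of $J_0(\gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) This follows from~\eqref{eq:Sum} and from Lemma~\ref{lem:Cut} with $x=x_0$ and $y=y_0$.

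(b) Select every $2D$-th cut, where $D$ is a large multiple of $1+e$. By Lemma~\ref{lem:Morse}, the path passes within $R(1+e)$ of each selected cut. The time of such a visit differs by at most $R(1+e)+e$ from the distance between the starting point and the cut. So, by (a), the visits occur in order. Among $e+1$ stretches between consecutive visits, one is tight. Lemma~\ref{lem:Cut} applies to this stretch and to its middle cut.

(c) Using (b) repeatedly, reroute an $e$-tight word through cuts that divide $\gamma$ into parts with at most $3D_e$ pieces. The word is tight on all but at most $e$ of these parts. We conclude by applying~\eqref{eq:Diam} to the exceptional parts and (a) to the others.
\end{proof}

\subsection{The factorization into blocks}
A piece between two cuts, considered up to translation, is a \emph{block}. A concatenation of blocks is a \emph{chain}. There is exactly one way to concatenate two blocks, since sweeps must alternate at the junction.

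We may normalize the height so that each cut is halfway up its run. The height is then smaller everywhere before a cut, and larger everywhere after it. Hence, whether a run inside a piece is a pivot depends only on that piece. It follows that any initial piece, any chain and any final piece can be concatenated, and that the cuts of the result are exactly the junctions. With the evident notation for the generating functions of paths without cuts, initial pieces, final pieces and blocks, we obtain
\begin{equation}\label{eq:Renewal}
Z(z)=Z_0(z)+\frac{Z_{\rm in}(z)\,Z_{\rm fin}(z)}{1-I(z)}.
\end{equation}

\begin{prop}\label{prop:Gap}
The set of all pieces is rare, and $I(\rho)=1$. For each nonempty chain $y$, the set of normal paths that do not contain $y$ as a union of consecutive blocks is rare.
\end{prop}

\begin{proof}
Regard a piece as a normal path $x$ in its own right. It has no long pivot, except possibly its first and last runs. Outside a rare set, it has at least $|x|/2T-2$ other pivots. Choose any $j$ of these, and lengthen each by $2M$ sweeps. This does not change which runs are pivots. So $x$ and the chosen pivots can be recovered from the result $x'$. By Lemma~\ref{lem:Morse}, subdividing $x$ at a vertex of each chosen pivot increases the total distance by at most $2Rj$. Thus $|x'|\leq|x|+Cj$. Summing over the pieces outside the rare set, we get
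\[
\sum_x z^{|x|}(1+z^C)^{|x|/2T-2}\leq Z(z)<\infty\qquad(0<z<\rho).
\]
Taking $z$ close to $\rho$ proves the first statement. Since $Z$ converges below $\rho$ and diverges at $\rho$, Equation~\eqref{eq:Renewal} gives $I(\rho)=1$.

If $y$ has $k$ blocks, group the blocks of a path into packets of $k$. The packets different from $y$ have generating function $I(z)^k-z^{|y|}$, which is less than $1$ near $\rho$. The last statement follows.
\end{proof}

\section{Braids with two phases}\label{se:Phases}

This section is independent of \S\ref{se:Cuts}. A \emph{push} is a positive pure braid all of whose crossings involve the last strand.

\begin{thm}\label{thm:Phases}
For every sufficiently large $n$, there is an integer $e_0$ with the following property. For every $r\geq1$, there is a pure braid $\beta\in B_n$ such that:
\begin{enumerate}[(a)]
\item $\ell(P\beta P\Delta^j)\geq2\ell(P)+\ell(\beta)$ for every push $P$ and every $j\in\Z$, with strict inequality if $j\neq0$;
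\item $\ell(\beta\Delta^{2i})\leq\ell(\beta)+e_0$ for $0\leq i\leq r$.
\end{enumerate}
\end{thm}

In the braid $\beta$, one strand weaves through three thick cables. The cables may stay at rest, or they may move periodically so as to shorten the route of this strand. The two phases cost almost the same, and the second one produces a full twist in each period. However, passing from one phase to the other has a definite cost.

Throughout this section, the constants in $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $n\to\infty$, uniformly in $r$.

\subsection{Reduction to four strands}
Let $w=\lfloor n/21\rfloor$, $w_1=8w$ and $w_2=w_3=w$. Consider four strands, one of which is called \emph{light}; the other three are \emph{heavy} and have weights $w_1,w_2,w_3$. Let $\omega$ be a pure braid on these strands in which only the light one moves. Replace the heavy strands by cables of $w_1,w_2,w_3$ parallel strands. To the right of these $10w+1$ strands, add an \emph{outer cable} of $n-10w-2$ strands, and then one last strand. We define $\beta$ as the cabled braid $\omega$, followed by $r$ negative turns of the outer cable around the first $10w+1$ strands. Put
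\[
N_-=(10w+1)(n-10w-2),\qquad\Lambda=N-10w-2N_-=w^2/2+O(w).
\]

\begin{defi}
The \emph{cost} of a word on the four strands is the sum of the costs of its letters. A crossing of the light strand with the heavy strand $i$ costs $w_i$. A \emph{heavy crossing}, between two heavy strands $i$ and $k$, costs $\Lambda/3$ if it is positive and $2w_iw_k-\Lambda/3$ if it is negative. We denote by $c_j(\omega)$ the least cost of a word for $\omega\Delta_4^j$, where $\Delta_4$ is the half twist of $B_4$.
\end{defi}

For large $n$, all costs are positive, and a negative heavy crossing costs at least $\Lambda$.

\begin{lem}\label{lem:Cable}
For every push $P$ and every $j$, we have
\[
\ell(P\beta P\Delta^j)\geq2\ell(P)+2rN_-+c_j(\omega).
\]
Equality holds if $j$ is even and $0\leq j\leq2r$.
\end{lem}

\begin{proof}
Take a word for $P\beta P\Delta^j$. Let $N_+$ be the number of pairs of strands that lie in one cable or contain the last strand. By counting crossings with signs, we see that these pairs cross at least $2\ell(P)+jN_+$ times in total. Similarly, the outer cable crosses the first $10w+1$ strands at least $(2r-j)N_-$ times.

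Now keep only the light strand and one random strand from each of the three inner cables. Count the crossings of the resulting word with weights $w_i$ and $w_iw_k$. The average of this count is the number of crossings not yet considered, so some choice gives at most that number. The word obtained represents $\omega\Delta_4^j$, so the signed number of crossings of any two heavy strands is $j$. As $\Lambda=N_+-N_-+\sum_{i<k}w_iw_k$, its cost is its weighted count plus $j(N_+-N_-)$. The inequality follows.

For the equality, cable a cheapest word for $\omega\Delta_4^j$. Then add $j$ half twists inside each of the four cables, $r-j/2$ negative turns of the outer cable, and $j/2$ positive turns of the last strand around all the others.
\end{proof}

It is therefore enough to find $\omega$ such that
\begin{equation}\label{eq:Goal}
c_j(\omega)>c_0(\omega)\ \text{ for }j\neq0,\qquad c_{2i}(\omega)\leq c_0(\omega)+O(w^2)\ \text{ for }0\leq i\leq r.
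\end{equation}

\subsection{Markings}
Let $\Sigma$ be the plane punctured at the three heavy points, with a fixed complete hyperbolic metric of finite area. We use the standard description of curves on a four-punctured sphere by \emph{slopes}, that is, primitive vectors of $\Z^2$ up to sign; see~\cite{FM}. The curve of slope $a$ surrounds two heavy points. The \emph{arc of slope $a$} is disjoint from it and joins the third heavy point to $\infty$. This point depends only on $a$ modulo $2$, and we give the weight $8w$ to the class of $(1,0)$. The arc of slope $a$ meets the curve of slope $b$ in $|\det(a,b)|$ points.

A \emph{state} is an element of $B_4/\langle\Delta_4\rangle$, the strands being labelled by their initial positions. At the end of a braid, the four points lie on a horizontal line. Draw the two vertical rays from each heavy point, and pull these six rays back to $\Sigma$ along the motion of the heavy points. The two rays of the leftmost heavy point have a common slope $a$, those of the rightmost have a common slope $b$, and those of the middle one have slopes $a\pm b$. The edge $\{a,b\}$ of the Farey graph is the \emph{marking} of the state.

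The states with a given marking correspond to the \emph{faces} cut out by the lifted rays in the universal cover of $\Sigma$: one records the face that contains the light point. These states form a tree, whose edges are the crossings of the light strand. The group $\pi_1(\Sigma)\subseteq B_4$ acts on each of these trees by left multiplication.

A heavy crossing replaces the marking by another side of an adjacent Farey triangle. The markings thus form a tree of oriented triangles. Positive crossings follow the orientation, and negative crossings go against it.

Let $a_-=(-1,1)$ and $a_+=(1,2)$. Let $g_\pm\in\pi_1(\Sigma)$ represent the figure-eight geodesic around the two points enclosed by the curve of slope $a_\pm$. This geodesic meets the arc of slope $a$ in $|\det(a_\pm,a)|$ points. Indeed, inside the curve, it meets a subarc separating the two points twice, and a subarc ending at one of them once. Hence, in the tree of a marking $x=\{a,b\}$, one period of the axis of $g_\pm$ has cost $2wV_\pm(x)$, where
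\[
wV_\pm(x)=w_a\alpha+w_b\alpha'+w_{a+b}\max(\alpha,\alpha'),\qquad\alpha=|\det(a_\pm,a)|,\quad\alpha'=|\det(a_\pm,b)|,
\]
and $w_a$ is the weight of the endpoint of the arc of slope $a$.

Three Farey triangles lie between $a_-$ and $a_+$; we call them \emph{central}. The following table lists their seven sides, and assigns a \emph{level} to each.
\[
\begin{array}{|r|c|c|c|}\hline
\text{marking}&\text{level}&6V_-&V_+\\\hline
x_0=\{(-1,1),(1,0)\}&0&54&22\\
\{(-1,1),(0,1)\}&0&54&28\\
x_1=\{(1,0),(0,1)\}&1&60&19\\
\{(1,0),(1,1)\}&1&72&19\\
\{(0,1),(1,1)\}&2&114&10\\
\{(0,1),(1,2)\}&3&168&2\\
\{(1,1),(1,2)\}&3&174&2\\\hline
\end{array}
\]
Any other marking receives the level of the nearest of these seven. A step away from the central triangles replaces one of $\alpha,\alpha'$ by $\alpha+\alpha'$. So it does not decrease $V_\pm$, and it increases $V_\pm$ when $\alpha\alpha'\neq0$. The table now gives the following lemma.

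\begin{lem}\label{lem:Table}
If the markings $x,x'$ have levels $l,l'$, then
\[
6V_-(x)+V_+(x')+7|l-l'|\geq76.
\]
Equality implies that $l=0$ and $x'=x_0$, or that $x=x_1$ and $l'=3$.\qed
\end{lem}

The level changes, by $1$, along exactly two edges of each central triangle. Hence there is a function $\psi$ on markings, constant on every other triangle, such that
\[
\Lambda/3=\psi(x')-\psi(x)+\tfrac12\Lambda\,|l-l'|
\]
for each oriented edge $x\to x'$ of a central triangle. The \emph{adjusted cost} of a word is its cost minus the increase of $\psi$ along it. Call a heavy crossing \emph{wasted} if it is negative or lies in a triangle that is not central. Then a heavy crossing has adjusted cost at least $\frac12\Lambda|l-l'|$, and at least $\frac12\Lambda|l-l'|+\Lambda/3$ if it is wasted.

\subsection{The route of the light strand}
Put $m=\lfloor\Lambda/14w\rfloor$ and $\nu=2mw$, so that $\Lambda=7\nu+O(w)$. We shall choose $m_1,\dots,m_r$ among the two values $m\pm\lfloor\sqrt m\rfloor$. We set
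\[
\omega_i=\prod_{k=1}^i\big(g_-^{3m}g_+^{m_k}g_-^{3m}\big),\qquad\omega=\omega_r.
\]
For $a=0,1$, fix a state $o_a$ on the axis of $g_-$ in the tree of $x_a$. We arrange the four strands so that $o_0$ is the initial state. The two states $\omega_io_0$ and $\omega_io_1$ are the \emph{checkpoints of index $i$}, for $0\leq i\leq r$. We call the factors $g_\pm$ of $\omega$ \emph{loops}, and we number them in order.

\begin{lem}\label{lem:Progress}
There is a real function on states, called \emph{progress}, with the following properties.
\begin{enumerate}[(a)]
\item One letter changes the progress by $O(1)$. The progress of a checkpoint of index $i$ is the number of loops of $\omega_i$, up to $O(1)$.
\item Consider a word without heavy crossings, with marking $x$, that goes from progress $s$ to progress $s'>s$. Its cost is at least the sum of $2wV_\pm(x)$ over the loops $g_\pm$ numbered between $s$ and $s'$, if we omit those within $O(1)$ of $s$, of $s'$, or of a change between $g_-$ and $g_+$.
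\item If moreover $x=x_a$, and the progress of $\omega_io_a$ lies between $s$ and $s'$ with a sufficiently large constant margin, then this word passes through $\omega_io_a$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $\omega$ on both sides by infinitely many loops $g_-$. The isometries $g_\pm$ of the hyperbolic plane are hyperbolic and have no common fixed point. So, for large $m$, the images of a base point under the prefixes of this word form a quasi-geodesic with absolute constants. Let $\mathcal L$ be the geodesic at bounded distance from it. Along each power of $g_\pm$, it stays close to a translate of the axis of $g_\pm$. Orthogonal projection to $\mathcal L$ assigns a loop number, up to $O(1)$, to every point and to every cusp.

The figure-eight geodesics have transverse self-intersections. Hence a lift of a simple geodesic can follow one of their lifts only for a bounded distance. Its projections to the translated axes and to $\mathcal L$ therefore have bounded diameter.

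Straighten the rays to geodesics. A face becomes an ideal polygon, possibly reduced to a line, whose at most four sides are lifts of simple geodesics. So its projection has bounded diameter, uniformly over all markings, and this defines the progress. Two faces related by one letter share an ideal vertex. For a heavy crossing, this is because the half twist is supported away from the vertical line through the light point. This proves (a).

Consider a lifted ray that crosses one of the translated axes at the loop numbered $k$, far from the ends of the corresponding power. Its two endpoints project within $O(1)$ of $k$. So it separates the faces of progress less than $k-O(1)$ from those of progress greater than $k+O(1)$. A word as in (b) must cross all such rays with $k$ well inside $[s,s']$, which proves (b). For (c), note that it crosses the two rays of the axis adjacent to the checkpoint.
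\end{proof}

A \emph{section of length $k\geq1$} is a word from a checkpoint of some index $i-k$ to a checkpoint of index $i$ that meets no checkpoint of intermediate index. It is \emph{of phase $a$} if $k=1$ and both its ends have marking $x_a$. We denote by $c_i^a$ the least cost of a section of phase $a$ ending at index $i$.

\begin{lem}\label{lem:Section}
Let $n$ be sufficiently large.
\begin{enumerate}[(a)]
\item A section of length $k$ that is of neither phase has adjusted cost at least $(76+\frac1{300})k\nu$.
\item A cheapest section of phase $0$ has no heavy crossing, and
\[c_i^0=2w(54m+22m_i)+O(w).\]
\item A cheapest section of phase $1$ has six heavy crossings, all positive, and
\[c_i^1=2w(60m+2m_i)+2\Lambda+O(w).\]
\end{enumerate}
\end{lem}

\begin{proof}
Following the axes in the tree of $x_0$ gives the upper bound for $c_i^0$. For $c_i^1$, follow $g_-$ with marking $x_1$, and $g_+$ with a marking of level $3$ from the table. Going there and back takes one positive turn around two central triangles and $O(1)$ other letters. Both upper bounds are $(76+o(1))\nu$.

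Consider now a section of length $k$. We may assume that its adjusted cost is at most $100k\nu$, so that it has $O(k)$ heavy crossings. Divide its loops into $2k$ \emph{halves}, each lying between a checkpoint position and the middle of an adjacent power of $g_+$. Divide the word accordingly, at the first times when the progress reaches the inner division points.

Parametrize a half $H$ by $s\in[0,1]$, starting from its checkpoint end, so that $[0,\frac12]$ covers its loops $g_-$ uniformly and $[\frac12,1]$ covers its loops $g_+$ uniformly. Let $x(s)$ be the marking when the progress first reaches the position $s$. Let $T_H$ be the total variation of the level in this part of the word, and let $W_H$ be its number of wasted crossings. Truncating $V_\pm$ at $200$, we put
\[
E_H=\int_0^{1/2}\Big(6V_-(x(s))+V_+(x(1-s))+7T_H\Big)\,ds+2W_H.
\]
We apply Lemma~\ref{lem:Progress}(b) to the $O(k)$ stretches without heavy crossings. It shows that the adjusted cost of the section is at least $\nu\big(\sum_HE_H-o(k)\big)$.

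By Lemma~\ref{lem:Table}, the integrand is an integer that is at least $76$, so $E_H\geq38$. Call $H$ \emph{good} if $E_H<38+\frac1{100}$. In a good half there is no wasted crossing, and the integrand equals $76$ for some $s\in(\frac14,\frac12)$. So there are two types of good halves:
\begin{enumerate}
\item[(0)] $T_H=0$, the level is always $0$, and $x(1-s)=x_0$;
\item[(1)] $T_H=2$, $x(s)=x_1$, and $x(1-s)$ has level $3$. The level is then monotone, and equal to $1$ between the checkpoint end and the position $s$.
\end{enumerate}
Adjacent good halves have the same type, since their levels agree at the junction.

A closed walk of markings with constant level and no wasted crossing is trivial. Suppose that the two halves adjacent to an intermediate checkpoint position are good. Then there is no heavy crossing between the two occurrences of $x_0$, or of $x_1$, provided by (0) or (1). By Lemma~\ref{lem:Progress}(c), the section meets an intermediate checkpoint, which is excluded. Hence at least $k-1$ halves are not good. If $k=1$ and the end markings differ, then again some half is not good. In the situation of (a), at least $k/2$ halves are thus not good, and (a) follows.

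In a cheapest section of phase $a$, both halves are good by the upper bounds, and they are of type $(a)$. For $a=0$, the walk of markings is trivial. For $a=1$, it has no wasted crossing and its level has total variation $4$, so it consists of six positive crossings. It also avoids level $0$, so that $6V_-\geq60$ and $V_+\geq2$ along it. In both cases, Lemma~\ref{lem:Progress}(b) gives the lower bound up to $O(w)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Phases}}
By Lemma~\ref{lem:Section}, we have
\[
c_i^1-c_i^0=40w(m-m_i)+O(w).
\]
This difference is $O(w^{3/2})$, and the choice of $m_i$ gives it either sign. We choose the $m_i$ successively so that the sum of $c_i^1-c_i^0$ over any interval of indices is $O(w^{3/2})$. It remains to verify~\eqref{eq:Goal}.

A word for $\omega\Delta_4^j$ goes from $o_0$ to $\omega o_0$, so its cost equals its adjusted cost. Divide it each time it reaches a checkpoint of larger index than before. We obtain a sequence of sections, followed by a remainder of nonnegative adjusted cost. Compare each section with the sum of the corresponding $c_i^0$. A section of neither phase costs at least $\nu/400$ more. A maximal sequence of sections of phase $1$ saves at most $O(w^{3/2})=o(\nu)$, and it is preceded by a section of neither phase.

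The cost of the word is therefore at least $\sum_ic_i^0$. Equality holds exactly when all sections are cheapest sections of phase $0$ and the remainder is empty. There is then no heavy crossing, so $j=0$. This proves the first part of~\eqref{eq:Goal}.

For the second part, go from $o_0$ to $o_1$ by a fixed word. Follow $i$ cheapest sections of phase $1$, return to marking $x_0$ by the inverse of the fixed word, and finish with cheapest sections of phase $0$. The signed number of heavy crossings is $6i$, so $j=2i$. The cost is $\sum_kc_k^0+O(w^2)$. By Lemma~\ref{lem:Cable}, the theorem is proved.\qed

\section{Growth series and reduced words}\label{se:Count}

From now on, $n$ is large enough for Theorem~\ref{thm:Phases} to hold.

\subsection{From braids to chains}
Consider the pushes $P_L=(f^M\sigma_{n-1}^2)^L$. The normal path of $P_L$ consists of $L$ long runs, each followed by two edges.

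\begin{lem}\label{lem:Chain}
Let $\beta\in B_n$ satisfy $|P_L\beta P_L|=2\ell(P_L)+\ell(\beta)$ for all $L$. Then there are a chain $y$ and integers $a,L$ such that $a+J_e(\beta)\subseteq J_e(y)$ for all $e$, and $J_0(y)\subseteq a+J_0(P_L\beta P_L)$.
\end{lem}

\begin{proof}
The points $P_L$ and $P_L\beta$ lie on a tight path from $1$ to $P_L\beta P_L$. By Lemma~\ref{lem:Log}, the normal path of $P_L\beta P_L$ begins with all but $O(\log L)$ runs of the first copy of $P_L$, and ends with all but $O(\log L)$ runs of the second. It has $O(\log L)$ edges in between, the constants now depending on $\beta$. For large $L$, its first and last runs are therefore long pivots. Let $y$ be the chain between their cuts. Up to powers of $\Delta$ on both sides, it represents $P'\beta P''$, where $P'$ is a suffix and $P''$ is a prefix of the word $P_L$. Both inclusions follow from~\eqref{eq:Sum}.
\end{proof}

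Together with Theorem~\ref{thm:Phases}, this gives, for each $r$, a chain $y_r$ and an integer $a_r$ with
\begin{equation}\label{eq:Gain}
J_0(y_r)=\{a_r\},\qquad\{a_r,a_r+2,\dots,a_r+2r\}\subseteq J_{e_0}(y_r).
\end{equation}

\subsection{Sums of sets of exponents}
Write $z=\rho-t$, with $t>0$ small. By Proposition~\ref{prop:Gap}, the generating function $1/(1-I(z))$ of chains has a simple pole at $\rho$. Let $\delta\geq0$ be the greatest common divisor of all differences of two elements of $J_0(b)$, as $b$ ranges over the blocks. In this subsection, we assume that $\delta>0$. For a chain $y$, the set $J_0(y)$ then lies in a single class modulo $\delta$.

\begin{lem}\label{lem:Fill}
Summing over all chains $y$, we have
\[
\sum_y\big(\wid(y)/\delta+1-\#J_0(y)\big)z^{|y|}=O(1/t).
\]
\end{lem}

\begin{proof}
Choose distinct blocks $b_1,\dots,b_p$ whose differences already generate $\delta\Z$, and let $J=\sum J_0(b_i)$. A numerical semigroup has finite complement. So the $k$-fold sum of $J$ contains every element of its class modulo $\delta$ between its extreme values, except within a bounded distance of these values.

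Suppose that each $b_i$ occurs at least $k$ times in $y$, with $k$ maximal. These occurrences give an arithmetic progression of difference $\delta$ and diameter at least $k\diam J-C\geq k-C$. Add the sets $J_0(b)$ of the remaining blocks one at a time. If $\wid(b)\leq k-C$, the progression is lengthened by $\wid(b)$; otherwise we only translate it. The coefficient of $z^{|y|}$ is therefore nonnegative and at most $C+\sum\wid(b)$, where the sum runs over the blocks $b$ of $y$ with $k<\wid(b)+C$.

The constant contributes $O(1/t)$. The chains with exactly $j$ occurrences of $b_i$ have generating function
\[
z^{j|b_i|}\big(1-I(z)+z^{|b_i|}\big)^{-j-1}\leq z^{-|b_i|}.
\]
Applying this on both sides of $b$, we bound the remaining contribution by a multiple of $\sum_b(\wid(b)+C)^3\rho^{|b|}$. This sum is finite by~\eqref{eq:Diam} and Proposition~\ref{prop:Gap}.
\end{proof}

Let $\nu_e(x)$ be the number of classes modulo $\delta$ met by $J_e(x)$. It equals $\delta$ for $e\geq e_1:=\delta N$. To a chain $y$, attach the function that sends $c\in\Z/\delta\Z$ to the least $e$ such that $J_e(y)$ meets the class of $J_0(y)+c$. There are finitely many such functions. By~\eqref{eq:Sum}, they can only decrease when the chain is extended. So there is a chain $s$ whose function is pointwise at most that of every other chain. Let $p$ be a chain with more than $D_{e_1}$ blocks.

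By Proposition~\ref{prop:Gap}, every $x\in X$ outside a rare set has a unique decomposition
\begin{equation}\label{eq:Decomp}
x=x'\,y\,x'',
\end{equation}
where $x'$ ends with the first occurrence of the chain $ps$, and $x''$ begins with its last occurrence. Here $x'$ and $x''$ range independently over rare sets, and $y$ ranges over all chains.

\begin{lem}\label{lem:Classes}
The number $\nu_e(x)$ depends only on $e$, $x'$ and $x''$. The set $J_e(x)$ contains $\nu_e(x)$ disjoint translates of $J_0(y)$, whose elements are at most
\[\max J_0(x)+|x'|+|x''|+e_1.\]
\end{lem}

\begin{proof}
We may assume that $e\leq e_1$. By Proposition~\ref{prop:Add}(b), an $e$-tight word for $x$ can be rerouted through a cut in each of the two distinguished copies of $p$. The chain between these cuts contains the copy of $s$ that ends $x'$. By the choice of $s$, we can replace the corresponding subword by one that is tight outside this copy, without increasing the length or changing the exponent modulo $\delta$. The new word passes through both ends of $y$ and is tight between them. Hence the subset
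\[
J_0(y)+\bigcup_{e'+e''=e}\big(J_{e'}(x')+J_{e''}(x'')\big)
\]
of $J_e(x)$ meets the same classes as $J_e(x)$. Both statements follow, using~\eqref{eq:Diam}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}}
Let $G_e(z)=\sum_{x\in X}\#J_e(x)\,z^{|x|}$. A braid $g$ is counted in $G_e$ exactly when $e\geq\ell(g)-|g|$. Therefore
\[
F_n(z)=(1-z)\sum_{e\geq0}z^eG_e(z).
\]
If $\delta=0$, we put $H_e=0$. Otherwise, summing over the decompositions~\eqref{eq:Decomp}, we put
\[
H_e(z)=\sum_x\nu_e(x)\frac{\wid(y)}{\delta}z^{|x|}.
\]
Since $\wid$ is additive, $\sum_y\wid(y)z^{|y|}=(1-I(z))^{-2}\sum_b\wid(b)z^{|b|}$. By Lemma~\ref{lem:Classes}, $H_e$ is thus meromorphic at $\rho$, with at most a double pole. It does not depend on $e$ for large $e$. So $H=(1-z)\sum_ez^eH_e$ is also meromorphic at $\rho$, and $H(\rho-t)=A/t^2+O(1/t)$ with $A\geq0$. We now estimate $G_e-H_e$.

\smallskip
\noindent\emph{Upper bound.} For every $L\geq1$, the number $\mu(x)$ is at most $1+L$ plus the sum of $|\gamma|$ over the pieces $\gamma$ of $x$ with $|\gamma|>L$. As pieces are rare, there is $\theta<1$ such that
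\[
\sum_x\mu(x)z^{|x|}=O(L/t+\theta^L/t^2).
\]
For a suitable $L$, this is $O(t^{-1}\log(1/t))$. If $\delta>0$, Proposition~\ref{prop:Add} and~\eqref{eq:Diam} give
\[
\#J_e(x)\leq\nu_e(x)\wid(y)/\delta+|x'|+|x''|+C(1+e)^3\mu(x),
\]
and the paths without a decomposition contribute $O(1+e)$ to $G_e$. If $\delta=0$, they give $\#J_e(x)\leq C(1+e)^3\mu(x)$. In both cases,
\[
G_e-H_e\leq C(1+e)^3\,t^{-1}\log(1/t).
\]

\smallskip
\noindent\emph{Lower bound.} We have $G_e-H_e\geq-C/t$ for all $e$. This is trivial if $\delta=0$, and follows from Lemmas~\ref{lem:Fill} and~\ref{lem:Classes} otherwise.

Now take $e=e_0$ and fix $r$. If $x$ contains the chain $y_r$, then~\eqref{eq:Gain} shows that $J_{e_0}(x)$ contains the $r$ integers $\max J_0(x)+2i$, for $1\leq i\leq r$. When $\delta>0$, at most $|x'|+|x''|+e_1$ of them lie in the translates given by Lemma~\ref{lem:Classes}. The paths that do not contain $y_r$ form a rare set. Hence
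\[
\liminf_{t\to0^+}\ t\,(G_{e_0}-H_{e_0})\geq r\lim_{t\to0^+}tZ(\rho-t)-C.
\]
The limit on the right is positive, and neither $C$ nor $e_0$ depends on $r$. Therefore $t(G_{e_0}-H_{e_0})\to+\infty$.

\smallskip
Summing over $e$, we conclude that $t(F_n-H)$ tends to $+\infty$ and is $O(\log(1/t))$. This is the stated expansion. If $F_n$ were algebraic, then $F_n-H$ would have a Puiseux expansion at $\rho$. It would then be equivalent to a constant times a power of $t$, which these two estimates exclude.\qed

\begin{proof}[Proof of Corollary~\ref{cor:Main}]
A language containing exactly one reduced word for each braid has generating function $F_n$. An unambiguous context-free language, and in particular a regular language, has an algebraic generating function~\cite{FS}. Finally, the language of an automatic structure has a regular sublanguage with exactly one word for each element~\cite[Theorem~2.5.1]{Ep}.
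\end{proof}

\subsection{Proof of Theorem~\ref{thm:Red}}
Deleting strands does not increase length. So, for $n'\leq n$, the language $\Red(B_{n'})$ is the restriction of $\Red(B_n)$ to a smaller alphabet. We may therefore assume that $n$ is a multiple of $4$, so that $N$ is even.

Let $s$ be a simple braid with $N/2$ crossings, none of which involves the last strand. Give weight $-1$ to the pairs of strands that cross in $s^{-1}$, and weight $1$ to the others. The weights add up to $0$, so the weighted signed count of crossings is a lower bound for $|\cdot|$. This shows that Lemma~\ref{lem:Chain} applies to $s^{-1}$, and that $0,1\in J_0(s^{-1})$. Doubling the resulting chain, we obtain a chain $v$ such that $J_0(v)$ contains three consecutive integers $i-1,i,i+1$. Let $V$ be a tight word for $v\Delta^i$.

Suppose that a deterministic automaton with $Q$ states recognizes $\Red(B_n)$. Put $e=e_0+N$, and fix a chain $p$ with more than $D_e$ blocks. Let $L$ be large in terms of $Q$, $e$, $p$ and $v$, and let $r$ be large in terms of $L$. We set $y=y_rp$ and $\pi(j)=\ell(y\Delta^j)-|y|$.

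By~\eqref{eq:Gain}, we have $\pi\leq e$ on an interval of length $2r$, whereas the zeros of $\pi$ form a set of diameter $\wid(p)$. Start at a point of this interval far from the zeros. As long as it is possible, move by at most $L$ to a point where $\pi$ is smaller. After at most $e$ moves, we reach an integer $j$ such that
\begin{equation}\label{eq:Local}
0<\pi(j)\leq e,\qquad\pi(j')\geq\pi(j)\ \text{ whenever }|j'-j|\leq L.
\end{equation}
Let $W$ be a reduced word for $y\Delta^j$. Let $V_k$ be the concatenation of $k$ copies of $V$, with $\tau$ applied where necessary, so that $WV_k$ represents the chain $yv^k$ times $\Delta^{j+ki}$. Then $V_{2k}=V_2^k$, and $WV_k$ has length $|yv^k|+\pi(j)$. For large $k$, the exponent $j+ki$ belongs to $J_0(yv^k)$, so $WV_k$ is not reduced.

On the other hand, $WV_k$ is reduced for $k\leq2Q$. Indeed, a shorter word for the same braid would be $(\pi(j)-1)$-tight. By Proposition~\ref{prop:Add}(b), it could be rerouted through a cut in $p$. Replace its part after this cut by a tight word leading to the end of $y$. This changes the exponent by an amount bounded in terms of $Q$, $e$, $p$ and $v$. We would obtain $j'$ with $|j'-j|\leq L$ and $\pi(j')<\pi(j)$, contrary to~\eqref{eq:Local}.

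Thus the automaton accepts $WV_2^k$ for $0\leq k\leq Q$. Two of these words lead to the same state, so it accepts $WV_2^k$ for all $k$. This is a contradiction.\qed

\end{document}
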